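\documentclass[a4paper,11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\sfd}{\mathsf d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\CD}{\mathsf{CD}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\DD}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Curvature-Dimension conditions for convex transport costs and the endpoint $p=\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Synthetic bounds on Ricci curvature and dimension are expressed by convexity of entropy along optimal transports for the squared distance. We prove that the entropic condition $\CD^e(K,N)$, $1<N\le\infty$, is unchanged when the square is replaced by any strictly increasing convex function of the distance. The space may branch, have infinite mass, and fail to be locally compact.

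We also settle the endpoint $p=\infty$. The analogous condition along $W_\infty$-geodesics follows from $\CD^e(K,N)$ and implies $\CD^e(K,N+1)$, and the number $N+1$ cannot be lowered. In particular, $\CD(K,\infty)$ is the same condition for all $p\in[1,\infty]$, while for finite $N$ independence of $p$ fails exactly at $p=\infty$.
\end{abstract}

\tableofcontents

\section{Introduction}

On a Riemannian manifold, a lower bound $K$ on the Ricci curvature and an upper bound $N$ on the dimension can be read from the behaviour of entropy along $W_2$-geodesics. Lott--Villani \cite{LV} and Sturm \cite{St} turned this into a definition, $\CD(K,N)$, for metric measure spaces $(X,\sfd,\mm)$. For finite $N$ it uses R\'enyi entropies. Erbar, Kuwada and Sturm \cite{EKS} gave a version, $\CD^e(K,N)$, that uses only the Boltzmann entropy. The two coincide for $N=\infty$ and are equivalent on essentially non-branching spaces \cite{EKS,CMi,Li}.

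Kell \cite{Ke} introduced the analogous conditions $\CD_p(K,N)$ for the cost $\sfd^p$. Akdemir, Cavalletti, Colinet, McCann and Santarcangelo \cite[Theorem 1.1]{ACCMS}, building on Cavalletti--Milman \cite{CMi}, proved that $\CD_p(K,N)$ implies $\CD_q(K,N)$ when $p,q,N\in(1,\infty)$, $\mm(X)=1$, and the space is both $p$- and $q$-essentially non-branching. The exponent $1$ was treated under similar hypotheses in \cite{CGS}. These proofs go through a partition of the space into needles, and they do not cover $N=\infty$ or $p=\infty$. Gigli and Nobili \cite[Section 5.2]{GN} point out that it was not known whether $\CD(K,\infty)$ has any consequence for $q$-optimal plans when $q\neq2$.

Call a continuous, convex, strictly increasing function $h:[0,\infty)\to[0,\infty)$ a \emph{cost}. We write $\CD^e_h(K,N)$ for the entropic condition along transports that are optimal for $h(\sfd)$, and $\CD^e_\infty(K,N)$ for the condition along $W_\infty$-geodesics (Definition \ref{D:CD}). Throughout, $(X,\sfd)$ is complete and separable and $\mm$ is a Borel measure that is finite on bounded sets.

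\begin{theorem}[Independence of the cost]\label{T:1}
Let $K\in\R$ and $N\in(1,\infty]$. If $(X,\sfd,\mm)$ satisfies $\CD^e_g(K,N)$ for one cost $g$, then it satisfies $\CD^e_h(K,N)$ for every cost $h$.
\end{theorem}

The linear cost is allowed, and convexity cannot be dropped (Remark \ref{R:convex}). At the remaining endpoint the answer depends on $N$.

\begin{theorem}[The endpoint $p=\infty$ loses exactly one dimension]\label{T:2}
For $K\in\R$ and $N\in(1,\infty]$,
\begin{equation}\label{E:main}
\CD^e(K,N)\ \Longrightarrow\ \CD^e_\infty(K,N)\ \Longrightarrow\ \CD^e(K,N+1).
\end{equation}
In particular, $\CD(K,\infty)$ does not depend on $p\in[1,\infty]$. If $1<N<\infty$ and $1<N'<N+1$, there is a weighted interval that satisfies $\CD^e_\infty(0,N)$ but not $\CD^e(0,N')$.
\end{theorem}

Call a cost \emph{regular} if it is $C^2$ on $(0,\infty)$, with $h''>0$ and $r^2h''(r)$ bounded near $0$. The powers $r^p$, $p>1$, are regular. Hence the next statement contains \cite[Theorem 1.1]{ACCMS} and removes its assumption of finite mass.

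\begin{theorem}[R\'enyi formulation]\label{T:3}
Let $K\in\R$, $1<N<\infty$, and let $g,h$ be regular costs. If $(X,\sfd,\mm)$ is $g$-essentially non-branching and satisfies $\CD_g(K,N)$, then it satisfies $\CD^e_c(K,N)$ for every cost $c$ and for $c=\infty$. If it is also $h$-essentially non-branching, then it satisfies $\CD_h(K,N)$.
\end{theorem}

Two points are not addressed here. On branching spaces with $N<\infty$, our results concern the entropic condition only. Also, the particles of a $W_\infty$-geodesic need not follow constant speed geodesics of $X$. If this is added to the definition of $\CD^e_\infty$, our proof still gives \eqref{E:main}, but we do not know whether $N+1$ remains optimal.

\subsection{Structure of the paper}
Section \ref{S:pre} fixes the definitions and collects facts about entropy. Section \ref{S:HL} studies Kantorovich potentials for a regular cost. Section \ref{S:up} passes from an arbitrary cost to $p=\infty$, and Section \ref{S:down} returns to a regular cost. The three theorems are proved in Section \ref{S:main}.

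\subsection{Brief Overview}
In place of a partition into needles, we attach a random label $Y$ to each particle and apply the curvature hypothesis conditionally on $Y$. The transports obtained for different labels may overlap. The entropy lost in this way is measured by the uncertainty of the label given the position, so the task is to choose labels for which this uncertainty can be controlled.

In Section \ref{S:up} the label is a noisy value of the intermediate Kantorovich potential. In Section \ref{Ss:apriori} it is an upper bound for the distance travelled, chosen to be as uncertain as possible at the two ends. This yields optimal geodesics of finite entropy for every cost. In Section \ref{Ss:change} the label is an exact level of the potential, and the noise is put in the time variable. A third order inequality then makes the estimate sharp. For $p=\infty$ the noise must have the same size at both ends, which accounts for the extra dimension.

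Level sets of intermediate potentials and third order information were introduced for such purposes in \cite{CMi} and adapted to power costs in \cite{ACCMS}. Transports between thin layers of unequal thickness appear in \cite{CMo}, and the recoupling of geodesics at a common point appears in \cite{RS}.

\section{Prerequisites}\label{S:pre}

\subsection{Geodesics and Measures}
We describe couplings by random variables, write $Z\sim Z'$ for equality in law, and use the gluing lemma freely. Random points of $X$ take values in a bounded set unless stated otherwise. Curves are defined on $[0,1]$, and geodesics have constant speed. For a random curve $\gamma$ we put $L=\sfd(\gamma_0,\gamma_1)$.

Let $\mu_0,\mu_1$ be supported in a closed bounded set $S$. A coupling $(Z_0,Z_1)$ is \emph{$h$-optimal} if it attains $C_h=\min\E\,h(\sfd(Z_0,Z_1))$. The least essential supremum of $\sfd(Z_0,Z_1)$ is $W_\infty(\mu_0,\mu_1)$. By Kantorovich duality \cite[Theorem 5.10]{Vi} there are bounded continuous \emph{potentials} $\varphi,\psi$ on $S$ with
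\begin{equation}\label{E:dual}
\varphi(y_0)-\psi(y_1)\le h(\sfd(y_0,y_1)),
\end{equation}
such that a coupling is optimal exactly when it is concentrated on the set $\Gamma$ where equality holds.

Let $\{0,1\}\subset I\subset[0,1]$. We call $(Z_t)_{t\in I}$ an \emph{$h$-optimal chain} if $(Z_0,Z_1)$ is $h$-optimal and $\sfd(Z_s,Z_t)=|s-t|\,\sfd(Z_0,Z_1)$. For $I=[0,1]$ we call it an \emph{$h$-optimal geodesic}.

\begin{lemma}[Splicing]\label{L:splice}
Let $h$ be strictly convex and let $s<t$ be times of an $h$-optimal chain. Then $(Z_s,Z_t)$ is optimal for $h(\cdot/(t-s))$. Gluing in, between $s$ and $t$, any optimal chain for this cost with the same end laws gives another $h$-optimal chain.
\end{lemma}
\begin{proof}
For $0=t_0<\dots<t_n=1$ with increments $\Delta_j$, and any random points $Z_{t_j}$ with the given end laws, convexity gives
$\sum_j\Delta_j\,\E\,h(\sfd(Z_{t_{j-1}},Z_{t_j})/\Delta_j)\ge C_h$.
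Equality holds exactly for optimal chains. Both claims follow.
\end{proof}

We also use \emph{dyadic limits}. Suppose that, for each $n$, a family indexed by $2^{-n}\mathbb Z\cap[0,1]$ is $R$-Lipschitz in time, and that its marginals do not depend on $n$. By tightness, Kolmogorov's theorem and completeness, a subsequence converges in finite-dimensional distributions to a random $R$-Lipschitz curve.

\subsection{Entropy}
Put $\Ent(\rho\mm)=\int\rho\log\rho\,d\mm$, and $\Ent(\mu)=+\infty$ if $\mu\not\ll\mm$. Let $\DD$ be the set of probability measures with bounded support and finite entropy. We abbreviate $E_i=\Ent(\mu_i)$ and write $\Ent(Z)$ for the entropy of the law of $Z$.

On measures supported in a fixed closed bounded set, $\Ent$ is bounded below and has weakly compact sublevels. So uniformly bounded, equi-Lipschitz random curves whose entropies are bounded at each fixed time have a subsequence converging in law, and upper bounds on entropy pass to the limit. The same holds for finite families of random points. This replaces local compactness below.

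Let $\Ent(Z|Y)$ be the mean entropy of the conditional law of $Z$ given $Y$. For a bounded real $Y$, let $\Ent(Z,Y)$ be the entropy of the joint law relative to $\mm\otimes\mathcal L^1$. Let $H(Y)$ and $H(Y|Z)$ be the differential entropies, with Shannon's sign: $H(Y|Z)=-\E\log p(Y|Z)$ for the conditional density $p$, and $-\infty$ if there is no density. The chain rule reads
\begin{equation}\label{E:chain}
\Ent(Z,Y)=\Ent(Z|Y)-H(Y)=\Ent(Z)-H(Y|Z).
\end{equation}
All the terms $\Ent$ and $-H$ are bounded below, so all are finite as soon as one side is. Conditioning decreases $H$. Finally, Gibbs' inequality states that for $q\ge0$
\begin{equation}\label{E:gibbs}
H(Y|Z)\le-\E\log q(Y,Z)+\log\sup_x\int q(y,x)\,dy .
\end{equation}

\subsection{Curvature-Dimension conditions}
Let $\sigma^{(t)}_{K,N}(\theta)=\sin(t\theta\sqrt{K/N})/\sin(\theta\sqrt{K/N})$. This is read with $\sinh$ if $K<0$, as $t$ if $K\theta^2=0$, and as $+\infty$ if $K\theta^2\ge N\pi^2$. Let $\tau^{(t)}_{K,N}=t^{1/N}(\sigma^{(t)}_{K,N-1})^{1-1/N}$.

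\begin{definition}\label{D:CD}
The space satisfies $\CD^e_h(K,N)$ if any $\mu_0,\mu_1\in\DD$ are joined by an $h$-optimal geodesic $\gamma$ such that, with $\Theta^2=\E L^2$ and for all $t\in(0,1)$,
\begin{equation}\label{E:CD}
\begin{aligned}
e^{-\Ent(\gamma_t)/N}&\ge\sigma^{(1-t)}_{K,N}(\Theta)e^{-E_0/N}+\sigma^{(t)}_{K,N}(\Theta)e^{-E_1/N}&&(N<\infty),\\
\Ent(\gamma_t)&\le(1-t)E_0+tE_1-\tfrac K2t(1-t)\Theta^2&&(N=\infty).
\end{aligned}
\end{equation}
It satisfies $\CD^e_\infty(K,N)$ if the same holds with a random $W_\infty(\mu_0,\mu_1)$-Lipschitz curve $\gamma$. We omit the subscript when $h(r)=r^2$.
\end{definition}

By taking dyadic limits, one sees that the marginals of the curves allowed for $p=\infty$ are precisely the $W_\infty$-geodesics. We test on bounded supports so that all costs make sense on one class of measures.

At $t=1/2$, \eqref{E:CD} reads $\Ent(\gamma_{1/2})\le F_N(E_0,E_1,\Theta^2)$, where
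\[
F_N(a_0,a_1,\vartheta)=-N\log\frac{e^{-a_0/N}+e^{-a_1/N}}2+N\log\cos\sqrt{\frac{K\vartheta}{4N}},
\qquad F_\infty=\frac{a_0+a_1}2-\frac{K\vartheta}8,
\]
and $F_N=-\infty$ if $K\vartheta\ge N\pi^2$. The product formula for the cosine shows that $y\mapsto\log\cos\sqrt y$ is concave on $(-\infty,\pi^2/4)$. Hence $F_N$ is concave, and its last term is nondecreasing in $N$. Moreover $F_N$ is continuous into $[-\infty,\infty)$, is nondecreasing in $a_0,a_1$, satisfies $F_N\le F_\infty$, and increases by $b$ when $b$ is added to both $a_0$ and $a_1$. H\"older's inequality with exponents $(N+1)/N$ and $N+1$ gives
\begin{equation}\label{E:holder}
F_N(a_0+\log\alpha_0,a_1+\log\alpha_1,\vartheta)\le F_{N+1}(a_0,a_1,\vartheta)
\qquad(\alpha_i>0,\ \alpha_0+\alpha_1\le2).
\end{equation}
For $N=\infty$ this holds because $\alpha_0\alpha_1\le1$.

Below, $c$ denotes either a cost $g$ or the symbol $\infty$. In Sections \ref{S:up} and \ref{S:down} the hypothesis $\CD^e_c(K,N)$ is used only at $t=1/2$, in the following form.

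\begin{lemma}[Conditional midpoints]\label{L:cond}
Assume $\CD^e_c(K,N)$ and $\Ent(Z_i|Y)<\infty$ for $i=0,1$. There are $Z_0',Z',Z_1'$ with $(Z_i',Y)\sim(Z_i,Y)$ such that, for $L'=\sfd(Z_0',Z_1')$,
\[
\Ent(Z'|Y)\le F_N\big(\Ent(Z_0|Y),\Ent(Z_1|Y),\E L'^2\big).
\]
If $c=g$, then $Z'$ is a midpoint of $Z_0',Z_1'$ and $\E g(L')\le\E g(\sfd(Z_0,Z_1))$. If $c=\infty$ and $\sfd(Z_0,Z_1)\le R(Y)$, then $\sfd(Z_i',Z')\le R(Y)/2$.
\end{lemma}
\begin{proof}
Apply the definition to the conditional laws given $Y$, and then Jensen's inequality. The requirements on the law of the triple are Borel, so von Neumann's selection theorem makes the choice measurable in $Y$.
\end{proof}

The notions in Theorem \ref{T:3} are those of \cite{ACCMS}, with $h(\sfd)$ in place of $\sfd^p$; they refer to absolutely continuous $\mu_0,\mu_1$ of bounded support. The space is \emph{$h$-essentially non-branching} if every $h$-optimal geodesic between such measures is concentrated on a Borel set on which $\gamma\mapsto(\gamma_0,\gamma_t)$ is injective for each $t\in(0,1)$. It satisfies $\CD_h(K,N)$ if any such measures are joined by an $h$-optimal geodesic with marginals $\rho_t\mm$ such that $J(t)=1/\rho_t(\gamma_t)$ satisfies
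\begin{equation}\label{E:renyi}
J(t)^{1/N'}\ge\tau^{(1-t)}_{K,N'}(L)J(0)^{1/N'}+\tau^{(t)}_{K,N'}(L)J(1)^{1/N'}
\end{equation}
after taking expectations, for all $t\in(0,1)$ and $N'\ge N$. Our proof of Theorem \ref{T:3} gives this conclusion also for unbounded supports, whenever the transport cost is finite.

\section{Hopf-Lax transform with cost $h$}\label{S:HL}

Fix a regular cost $h$ and potentials as in \eqref{E:dual}. The \emph{length} of a pair $(y_0,y_1)\in\Gamma$ is $l=\sfd(y_0,y_1)$. The pair \emph{passes through} $(x,s)\in X\times(0,1)$ if $\sfd(y_0,x)\le sl$ and $\sfd(x,y_1)\le(1-s)l$; both are then equalities. Let $D$ be the set of points $(x,s)$ through which some pair passes. It is analytic, and the functions defined on it below are universally measurable.

\subsection{First and Second Order information}

\begin{lemma}[Speed]\label{L:speed}
If pairs of lengths $l,l'$ pass through $(x,s),(x,s')$ with $s\le s'$, then $sl\le s'l'$ and $(1-s)l\ge(1-s')l'$.
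\end{lemma}
\begin{proof}
Put $a=sl$, $b=(1-s)l$, and similarly $a',b'$. Applying \eqref{E:dual} to the two crossed pairs gives
$h(a+b)+h(a'+b')\le h(a+b')+h(a'+b)$.
By strict convexity, $(a'-a)(b'-b)\le0$. If $a>a'$, then $l>l'$ and so $b>b'$, which is impossible. If $b<b'$, then $l<l'$ and so $a<a'$, which is also impossible.
\end{proof}

Thus all pairs through $(x,s)$ have the same length $\ell(x,s)$. Let $D^+(x)=\{s:(x,s)\in D,\ \ell(x,s)>0\}$. By the lemma, $\log\ell(x,\cdot)$ is Lipschitz on the part of $D^+(x)$ in any compact subinterval of $(0,1)$. Define
\[
\varphi_s(x)=\sup_{y\in S}\big\{\varphi(y)-s\,h(\sfd(x,y)/s)\big\},\qquad s>0 .
\]
Convexity of $h$ and the triangle inequality give
\begin{equation}\label{E:HL}
\varphi_s(x)-\varphi_{s'}(x')\le(s'-s)\,h\big(\sfd(x,x')/(s'-s)\big),\qquad s<s'.
\end{equation}
If $(y_0,y_1)$ passes through $(x,s)$, then
\begin{equation}\label{E:affine}
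\varphi_s(x)=\varphi(y_0)-s\,h(l).
\end{equation}
Indeed, $\ge$ holds by definition, and $\le$ follows from \eqref{E:HL} with $(x',s')=(y_1,1)$, because $\varphi_1\le\psi$ on $S$.

The functions in the supremum have second derivatives in $s$ that are locally bounded, uniformly in $y$. So $s\mapsto\varphi_s(x)$ is locally semiconvex. Call $(x,s)$ \emph{good} if $s$ is a non-isolated point of $D^+(x)$ at which this function is twice differentiable. For each $x$, almost every $s\in D^+(x)$ gives a good point. At good points put
\[
z(x,s)=\frac{\partial_s^2\varphi_s(x)}{\ell^2h''(\ell)},\qquad \ell=\ell(x,s).
\]
By \eqref{E:affine}, at every $s\in D^+(x)$ the function $\varphi_\cdot(x)$ is touched from below by a $C^2$ function of slope $\ell h'(\ell)-h(\ell)$. This slope lies between the one-sided derivatives of $\varphi_\cdot(x)$. Differentiating it along $D^+(x)$ at a good point, and using Lemma \ref{L:speed}, we obtain
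\begin{equation}\label{E:z}
\partial_s\varphi_s=\ell h'(\ell)-h(\ell),\qquad \partial_s\ell=\ell z,\qquad -\frac1s\le z\le\frac1{1-s}.
\end{equation}

\subsection{Third order inequality}
The next lemma is a finite-difference form of the inequality $z'\ge z^2$ of \cite{CMi,ACCMS}.

\begin{lemma}[Third order inequality]\label{L:third}
Let $\gamma$ be a geodesic with $(\gamma_0,\gamma_1)\in\Gamma$. Let $s_1-s_0=2r>0$ and suppose that both points $(\gamma_{s_i},s_i)$ are good. With $z_i=z(\gamma_{s_i},s_i)$,
\begin{equation}\label{E:third}
(1-2rz_0)(1+2rz_1)\ge1,\qquad \frac1{1-rz_0}+\frac1{1+rz_1}\le2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $l$ be the length of $\gamma$. By \eqref{E:HL} and \eqref{E:affine}, the function
\[
(u_0,u_1)\mapsto(u_1-u_0)\,h\Big(\frac{2rl}{u_1-u_0}\Big)-\varphi_{u_0}(\gamma_{s_0})+\varphi_{u_1}(\gamma_{s_1})
\]
is nonnegative and vanishes at $(s_0,s_1)$. It has a second order expansion there, with Hessian
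\[
\frac{l^2h''(l)}{2r}\begin{pmatrix}1-2rz_0&-1\\-1&1+2rz_1\end{pmatrix}.
\]
The determinant is nonnegative, which is the first inequality. The second is a rearrangement of the first, since $1-rz_0$ and $1+rz_1$ are positive by \eqref{E:z}.
\end{proof}

\subsection{Time propagation of level sets}\label{Ss:levels}
Fix $t\in(0,1)$. The \emph{level} of $(y_0,y_1)\in\Gamma$ is $\varphi(y_0)-th(l)=\psi(y_1)+(1-t)h(l)$. By \eqref{E:affine}, every pair through $(x,s)$ has level
\[
\Phi(x,s)=\varphi_s(x)+(s-t)h(\ell(x,s)).
\]
This function is locally Lipschitz on $D^+(x)$. By \eqref{E:z}, at good points
\begin{equation}\label{E:w}
\partial_s\Phi=\ell h'(\ell)\,w,\qquad\text{where } w=1+(s-t)z\ \text{ lies between }\ \frac ts\ \text{ and }\ \frac{1-t}{1-s}.
\end{equation}

\begin{lemma}[Rigidity of a level]\label{L:rigid}
If $(y_0,y_1),(y_0',y_1')\in\Gamma$ have the same level and lengths $l,l'$, then
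\[
\sfd(y_0,y_1')\ge tl+(1-t)l'.
\]
In case of equality, $l=l'$, and $(y_0,y_1')$ belongs to $\Gamma$ and has the same level. Moreover, $\Phi(x,\cdot)$ is injective on $D^+(x)$.
\end{lemma}
\begin{proof}
The first two claims follow from strict convexity and
\[
h(\sfd(y_0,y_1'))\ge\varphi(y_0)-\psi(y_1')=th(l)+(1-t)h(l')\ge h(tl+(1-t)l').
\]
If the two pairs pass through $(x,s)$ and $(x,s')$, then $\sfd(y_0,y_1')+\sfd(y_0',y_1)\le l+l'$. So equality holds for both crossed pairs, and $l=l'=\sfd(y_0,y_1')\le(s+1-s')l$. For $l>0$ this gives $s'\le s$, and $s=s'$ by symmetry.
\end{proof}

\section{Curvature-Dimension conditions: from a cost to $p=\infty$}\label{S:up}

For now we need only a rough form of this implication. Let $K^-=\max\{-K,0\}$.

\begin{proposition}[Semiconvexity along $W_\infty$-geodesics]\label{P:up}
Assume $\CD^e_c(K,N)$. Let $\mu_0,\mu_1\in\DD$ and $W=W_\infty(\mu_0,\mu_1)$. They are joined by a random $W$-Lipschitz curve with
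\[
\Ent(\gamma_t)\le(1-t)E_0+tE_1+\tfrac12K^-t(1-t)W^2 .
\]
\end{proposition}
\begin{proof}
By iteration and a dyadic limit, it suffices to find $Z_i\sim\mu_i$ and $Z$ with
\begin{equation}\label{E:upmid}
\sfd(Z_i,Z)\le W/2,\qquad \Ent(Z)\le\tfrac12(E_0+E_1)+\tfrac18K^-W^2 .
\end{equation}
This is immediate if $c=\infty$, so let $c=g$. Fix $n$ and consider the strictly convex cost $h=e^{ng}\ge1$. Let $(Z_0,Z_1)$ be $h$-optimal, with potentials $\varphi,\psi$, and put $L=\sfd(Z_0,Z_1)$.

\emph{Step 1: the label.} Let $\xi$ be an independent variable with density $c_k(1-\xi^2)^k$ on $(-1,1)$. Here $c_k=O(\sqrt k)$. Define $Y$ by the two equivalent equations
\[
\varphi(Z_0)-Y=\tfrac12h(L)(1-\xi),\qquad Y-\psi(Z_1)=\tfrac12h(L)(1+\xi).
\]
Its density given $(Z_0,Z_1)=(x_0,x_1)$ is
\[
P(y;x_0,x_1)=\frac{2c_k\,\big[4(\varphi(x_0)-y)_+(y-\psi(x_1))_+\big]^k}{h(\sfd(x_0,x_1))^{2k+1}} .
\]
Hence $H(Y|Z_i)\ge H_*:=-\E\log P(Y;Z_0,Z_1)>-\infty$. By \eqref{E:chain}, Lemma \ref{L:cond} applies and gives
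\begin{equation}\label{E:up1}
\Ent(Z')\le\tfrac12(E_0+E_1)+\tfrac18K^-\E L'^2+H(Y|Z')-H_* .
\end{equation}
The laws of $(Z_i,Y)$ are preserved, and $\E\log h(L')\le\E\log h(L)$ because $\log h=ng$. Therefore $\E\log P(Y;Z_0',Z_1')\ge-H_*$.

Let $q(y,x)$ be the supremum of $P(y;x_0,x_1)$ over the pairs in $S\times S$ that have $x$ as a midpoint, or $0$ if there are none. By \eqref{E:gibbs},
\begin{equation}\label{E:up2}
H(Y|Z')-H_*\le\log\sup_x\int q(y,x)\,dy .
\end{equation}

\emph{Step 2: the right side of \eqref{E:up2} is at most $o(1)$ as $k\to\infty$.} Fix $x$. For two pairs with midpoint $x$ and lengths $l,\tilde l$,
\begin{equation}\label{E:up3}
\varphi(x_0)-\psi(\tilde x_1)\le h\big(\tfrac{l+\tilde l}2\big)\le\tfrac12\big(h(l)+h(\tilde l)\big).
\end{equation}
So there is $V\in\R$ with $\varphi(x_0)-h(l)/2\le V\le\psi(x_1)+h(l)/2$ for all such pairs. It follows that $P(y;x_0,x_1)\le P_{h(l)}(y)$, where
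\[
P_a(y)=\frac{2c_k}a\Big(1-\frac{4(y-V)^2}{a^2}\Big)_+^k
\]
is a probability density.

Fix $\delta\in(0,1)$ and call a pair \emph{tight} if $\varphi(x_0)-\psi(x_1)\ge(1-\delta)h(l)$. For two tight pairs, \eqref{E:up3} and its symmetric version give $(1-\delta)(h(l)+h(\tilde l))\le2h(\frac{l+\tilde l}2)$. Strict convexity on $[0,\operatorname{diam}S]$ then yields $h(l)/h(\tilde l)\le1+\omega(\delta)$, where $\omega(0+)=0$ and $\omega$ is independent of $x$ and $k$. If $a$ is the supremum of $h(l)$ over tight pairs, all of them satisfy $P\le(1+\omega(\delta))P_a$.

The other pairs satisfy $P\le2c_k(1-\delta)^{2k}$, and $P$ vanishes for $y$ outside a fixed bounded interval. Hence
$\int q(y,x)\,dy\le1+\omega(\delta)+Cc_k(1-\delta)^{2k}$, which proves the claim.

\emph{Step 3: the lengths.} Put $v=\varphi(Z_0')-\psi(Z_1')\in(0,h(L')]$. Then $\E v=\E h(L)\le h(W)$. Since $v^2\ge4(\varphi(Z_0')-Y)(Y-\psi(Z_1'))$,
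\[
\E\log v\ge\E\log h(L)+\tfrac12\E\log(1-\xi^2)\ge\E\log h(L')-o(1)\qquad(k\to\infty).
\]
As $h(L')-v\le h(\operatorname{diam}S)\log(h(L')/v)$, we get $\E h(L')\le h(W)+o(1)$.

Choose $k=k(n)$ so that $\E h(L')\le2h(W)$ and the right side of \eqref{E:up2} is at most $1/n$. For each $\ve>0$,
\[
\mathbb P(L'\ge W+\ve)\le2e^{-n(g(W+\ve)-g(W))}\to0 .
\]
By \eqref{E:up1}, a subsequential limit of $(Z_0',Z',Z_1')$ exists and satisfies \eqref{E:upmid}.
\end{proof}

\section{Curvature-Dimension conditions: from $p=\infty$ to a cost}\label{S:down}

In this section we assume $\CD^e_c(K,N)$.

\subsection{An a priori entropy bound}\label{Ss:apriori}

\begin{proposition}[Optimal geodesics of finite entropy]\label{P:apriori}
Let $h$ be a cost, $\theta\in(0,1)$, and let $\mu_0,\mu_1\in\DD$ be supported in $S$. Put $R=\operatorname{diam}S+1$. They are joined by an $h$-optimal geodesic such that, for $0<t<1$,
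\begin{equation}\label{E:apriori}
\Ent(\gamma_t)\le(1-t)E_0+tE_1+\tfrac12K^-R^2t(1-t)+t\log\frac1\theta+\log\max\Big\{\frac1{1-t},\frac\theta t\Big\}.
\end{equation}
\end{proposition}
\begin{proof}
Fix $\delta>0$. Let $\mathcal A$ consist of the triples $(Z_0,Z_1,Y)$ with
\[
Z_i\sim\mu_i,\qquad \sfd(Z_0,Z_1)\le Y\le R,\qquad \E h(Y)\le C_h+\delta,
\]
and put
\[
\Sigma=\sup_{\mathcal A}\,\min\{H(Y|Z_0),\,H(Y|Z_1)-\log\theta\}.
\]
We have $\Sigma\le\log R$. Adding a small positive uniform noise to the length of an optimal coupling shows that $\Sigma>-\infty$. Choose a triple whose value is at least $\Sigma-\delta$.

Apply Proposition \ref{P:up} conditionally on $Y$, choosing measurably as in Lemma \ref{L:cond}. We obtain a $Y$-Lipschitz curve $\gamma$ with $(\gamma_i,Y)\sim(Z_i,Y)$. By \eqref{E:chain},
\begin{equation}\label{E:ap1}
\Ent(\gamma_t)\le(1-t)E_0+tE_1+\tfrac12K^-R^2t(1-t)+H(Y|\gamma_t)-(\Sigma-\delta)+t\log\frac1\theta .
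\end{equation}

Fix $t$. Let $(\tilde\gamma,\tilde Y)$ be a copy of $(\gamma,Y)$ with $\tilde\gamma_t=\gamma_t$, conditionally independent of $(\gamma,Y)$ given this point. Put $Y^*=tY+(1-t)\tilde Y$. By the triangle inequality and convexity of $h$, the triple $(\gamma_0,\tilde\gamma_1,Y^*)$ belongs to $\mathcal A$. Moreover,
\begin{align*}
H(Y^*|\gamma_0)&\ge H(Y^*|\gamma_0,\gamma_t,Y)=H(Y|\gamma_t)+\log(1-t),\\
H(Y^*|\tilde\gamma_1)&\ge H(Y^*|\tilde\gamma_1,\gamma_t,\tilde Y)=H(Y|\gamma_t)+\log t .
\end{align*}
Hence $H(Y|\gamma_t)+\log\min\{1-t,t/\theta\}\le\Sigma$. With \eqref{E:ap1}, this gives \eqref{E:apriori} up to an error $\delta$, for all $t$.

Let $\delta\to0$ and pass to a limit of $(\gamma,Y)$. The limit curve is $Y$-Lipschitz and $\E h(Y)\le C_h$. Since $h$ is strictly increasing, $Y=\sfd(\gamma_0,\gamma_1)$, and $\gamma$ is an $h$-optimal geodesic.
\end{proof}

\subsection{Change of variable formula}\label{Ss:change}
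Let $h$ be regular, fix $t\in(0,1)$, and use the notation of Section \ref{S:HL}. Let $\gamma$ be a random geodesic with $(\gamma_0,\gamma_1)\in\Gamma$. Assume that $L$ is bounded away from $0$ and that $E(s)=\Ent(\gamma_s)$ is locally bounded on $(0,1)$.

The law of $\gamma_s$ is absolutely continuous. So by Fubini's theorem, for almost every $s$ the point $(\gamma_s,s)$ is almost surely good. For $0<r<\min\{t,1-t\}$ write
\[
s_0=t-r,\qquad s_1=t+r,\qquad w_i=w(\gamma_{s_i},s_i).
\]

\begin{proposition}[Entropy inequality on a level]\label{P:change}
For almost every $r$ the following holds. Let $\alpha_0,\alpha_1>0$ satisfy $\alpha_0+\alpha_1\le2$; if $c=\infty$, let $\alpha_0=\alpha_1=1$. Then there are a random point $Z$ and a random pair in $\Gamma$ passing through $(Z,t)$, whose two ends and length have the laws of $\gamma_0$, $\gamma_1$ and $L$ respectively, such that
\begin{equation}\label{E:change}
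\Ent(Z)\le F_N\big(E(s_0)-\E\log(\alpha_0w_0),\ E(s_1)-\E\log(\alpha_1w_1),\ 4r^2\,\E L^2\big).
\end{equation}
\end{proposition}
\begin{proof}
Take $r$ such that both $s_i$ are almost surely good times and are Lebesgue points of $s\mapsto E(s)-\E\log w(\gamma_s,s)$. Let $\ve,\eta>0$ be small. Let $A$ be the level of $(\gamma_0,\gamma_1)$, let $\bar L=\eta\lfloor L/\eta\rfloor$, and let $U$ be uniform on $[0,1]$ and independent of $\gamma$. Define
\[
T_i=t+(s_i-t+\ve\alpha_iU)\frac{\bar L}L,\qquad Z_i=\gamma_{T_i},\qquad Y=(A,\bar L),\qquad b=\E\log(Lh'(L)).
\]
Below, $o(1)$ refers to letting first $\eta\to0$ and then $\ve\to0$.

\emph{Step 1: entropy at the two ends.} Let $\rho(x,s)$ be a jointly measurable density of $\gamma_s$. Given $\gamma$, the time $T_i$ has a uniform density $p_i(s,L)$ on an interval of length $\ve\alpha_i\bar L/L$. Since $L=\ell(\gamma_s,s)$, the pair $(Z_i,T_i)$ has density $\rho(x,s)p_i(s,\ell(x,s))$.

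Now $A=\Phi(Z_i,T_i)$, and $\Phi(x,\cdot)$ is injective and locally Lipschitz. By the one-dimensional change of variables and \eqref{E:w},
\[
\Ent(Z_i,A)=\E\log\frac\rho w(Z_i,T_i)-\E\log\frac{\ve\alpha_i\bar L}L-b .
\]
The function $\log(\rho/w)(\gamma_s,s)$ is integrable for $\mathbb P\otimes ds$, locally in $s$. As $\eta\to0$, $p_i$ converges boundedly and almost everywhere to the uniform density on $[s_i,s_i+\ve\alpha_i]$. By the choice of $r$,
\begin{equation}\label{E:ch1}
\Ent(Z_i,A)=E(s_i)-\E\log(\alpha_iw_i)-\log\ve-b+o(1).
\end{equation}
In particular $H(A)$ is finite.

By injectivity of $\Phi(x,\cdot)$, the pair $(Z_i,A)$ determines $T_i$, and hence $L$ and $\bar L$. So, given $A$, the laws of $Z_i$ for the finitely many values of $\bar L$ are mutually singular. This gives
\begin{equation}\label{E:ch2}
\Ent(Z_i|Y)=\Ent(Z_i,A)+\kappa,
\end{equation}
where $\kappa$ is the sum of $H(A)$ and the discrete Shannon entropy of $\bar L$ given $A$. We may therefore apply Lemma \ref{L:cond}, and obtain $Z_0',Z',Z_1'$ and $L'=\sfd(Z_0',Z_1')$.

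\emph{Step 2: the new transport stays on the same level.} By gluing, choose copies $(\gamma^i,U_i)$ of $(\gamma,U)$ that produce $(Z_i',Y)$ in the same way as $(\gamma,U)$ produces $(Z_i,Y)$. Let $L_i$ be the length of $\gamma^i$ and $T_i'$ its time, so that $Z_i'=\gamma^i_{T_i'}$. Both geodesics have level $A$. By Lemma \ref{L:rigid},
\begin{equation}\label{E:ch3}
\begin{aligned}
L'&\ge\sfd(\gamma^0_0,\gamma^1_1)-T_0'L_0-(1-T_1')L_1\\
&\ge(t-T_0')L_0+(T_1'-t)L_1=(2r+\ve\alpha_1U_1-\ve\alpha_0U_0)\bar L=:\Delta .
\end{aligned}
\end{equation}
Given $Y$, both $U_i$ are uniform. We claim that $L'=\Delta$ and that $Z'$ is a midpoint of $Z_0',Z_1'$.

If $c=g$, the monotone coupling $U_0=U_1$ minimizes the conditional mean of $g(\Delta)$, because $g$ is convex. Hence $\E g(\Delta)\ge\E g(\sfd(Z_0,Z_1))\ge\E g(L')$, and the claim follows. If $c=\infty$, then $\sfd(Z_0,Z_1)=2r\bar L$. Hence $\sfd(Z_i',Z')\le r\bar L$ and $\Delta\le L'\le2r\bar L=\E[\Delta|Y]$, and the claim follows again.

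So equality holds throughout \eqref{E:ch3}. By Lemma \ref{L:rigid}, $L_0=L_1$, and $(\gamma^0_0,\gamma^1_1)$ is a pair in $\Gamma$ of length $L_0$ and level $A$. It passes through $(Z',T')$, where
\[
T'=\tfrac12(T_0'+T_1')\in[t,t+\ve].
\]

\emph{Step 3: entropy at the midpoint.} We have $A=\Phi(Z',T')$ and $L_0=\ell(Z',T')$. Thus \eqref{E:ch2} also holds for $Z'$, and Lemma \ref{L:cond} gives
\begin{equation}\label{E:ch4}
\Ent(Z',A)\le F_N\big(\Ent(Z_0,A),\Ent(Z_1,A),\E\Delta^2\big).
\end{equation}
For $s\in D^+(x)\cap[t,t+\ve]$ put $q(\Phi(x,s),x)=1/(\ell h'(\ell))$, with $\ell=\ell(x,s)$, and put $q=0$ elsewhere. By \eqref{E:w}, $\int q(y,x)\,dy\le\ve(1-t)/(1-t-\ve)$. Since $L_0\sim L$, \eqref{E:gibbs} yields
\[
H(A|Z')\le b+\log\ve+o(1).
\]
Combine this with \eqref{E:chain}, \eqref{E:ch1} and \eqref{E:ch4}. The terms $b+\log\ve$ cancel, and $\E\Delta^2\to4r^2\E L^2$. A subsequential limit of $(\gamma^0_0,Z',\gamma^1_1)$ has all the required properties.
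\end{proof}

\subsection{The midpoint inequality}
Put $N^*=N$ if $c$ is a cost, and $N^*=N+1$ if $c=\infty$.

\begin{corollary}[Midpoint inequality]\label{C:mid}
Let $h$ be regular. Any $\mu_0,\mu_1\in\DD$ are joined by an $h$-optimal chain $(Z_0,Z_{1/2},Z_1)$ with
\[
\Ent(Z_{1/2})\le F_{N^*}\big(E_0,E_1,\E\,\sfd(Z_0,Z_1)^2\big).
\]
\end{corollary}
\begin{proof}
Proposition \ref{P:apriori} gives a midpoint law $\mu\in\DD$. Apply it again, with the cost $h(2\,\cdot)$ and small $\theta$, to $(\mu_0,\mu)$ and to $(\mu_1,\mu)$. Splicing gives an $h$-optimal geodesic $\gamma$ for which $E(s)$ is locally bounded on $(0,1)$ and
\begin{equation}\label{E:window}
E(s)\le E_0+o(1),\qquad E(1-s)\le E_1+o(1)
\end{equation}
as $\theta\to0$, uniformly for $s\in[\theta/2,\theta]$.

Take $t=1/2$. We claim that for almost every $r$ there is an optimal chain, with length distributed as $L$, such that
\begin{equation}\label{E:mid1}
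\Ent(Z_{1/2})\le F_{N^*}\big(E(s_0),E(s_1),4r^2\,\E L^2\big).
\end{equation}
Suppose first that $L$ is bounded away from $0$, and put $\beta_i=\exp(-\E\log w_i)$. By Jensen's inequality and \eqref{E:third},
\[
\beta_0+\beta_1\le\E\big[1/w_0+1/w_1\big]\le2 .
\]
If $c$ is a cost, apply Proposition \ref{P:change} with $\alpha_i=\beta_i$. If $c=\infty$, apply it with $\alpha_i=1$ and use \eqref{E:holder} with the numbers $\beta_i$. Both cases give \eqref{E:mid1}. If $L=0$ almost surely, \eqref{E:mid1} is trivial.

In general, condition on the events $\{L=0\}$ and $\{2^j\le L<2^{j+1}\}$, $j\in\mathbb Z$, and mix the resulting chains. By Lemma \ref{L:speed}, the laws belonging to different events are mutually singular at each interior time, both for $\gamma$ and for the new chains. For mutually singular laws,
\[
\Ent\Big(\sum_jp_j\mu^j\Big)=\sum_jp_j\big(\Ent(\mu^j)+\log p_j\big).
\]
So \eqref{E:mid1} follows from the translation property and the concavity of $F_{N^*}$.

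Finally, choose such an $r$ with $s_0\in[\theta/2,\theta]$, use \eqref{E:window}, and pass to a limit as $\theta\to0$.
\end{proof}

\section{Main Theorems}\label{S:main}

\subsection{Independence of the cost}
\begin{proof}[Proof of Theorem \ref{T:1} and of \eqref{E:main}]
Assume $\CD^e_c(K,N)$ and let $h$ be regular. Start with the chain of Corollary \ref{C:mid}, and let $\Theta^2$ be its mean squared length. Inductively, on each dyadic interval of length $2^{-n}$, splice in the chain given by that corollary for the regular cost $h(2^n\,\cdot)$.

Every chain so obtained is $h$-optimal. Its length is $\ell(Z_{1/2},1/2)$, whose law never changes. So the midpoint inequality holds on each dyadic interval of length $2^{-n}$ with $\vartheta=4^{-n}\Theta^2$. The right sides of \eqref{E:CD} satisfy these same relations with equality. By induction, \eqref{E:CD} holds with $N^*$ at all dyadic times. A dyadic limit and lower semicontinuity give $\CD^e_h(K,N^*)$.

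An arbitrary cost $h$ is a locally uniform limit of regular costs $h_n$: mollify from the right and add $r^2/n$. The corresponding geodesics have bounded entropies, so a subsequence converges in law. The limit is $h$-optimal and satisfies \eqref{E:CD} with $N^*$. This proves Theorem \ref{T:1} and the second implication in \eqref{E:main}.

For the first implication, use $h_n(r)=r^n$ instead. The limit geodesic satisfies $(\E L^k)^{1/k}\le W_\infty(\mu_0,\mu_1)$ for every $k$, and is therefore $W_\infty(\mu_0,\mu_1)$-Lipschitz.
\end{proof}

\begin{remark}[Convexity is necessary]\label{R:convex}
Let $h$ be continuous and strictly increasing, and suppose that the Euclidean line satisfies $\CD^e_h(0,\infty)$. Let $\mu_0$ be uniform on $[0,2\ve]$ and let $\mu_1$ be its translate by $r>\ve$. The midpoint lies in an interval of length $2\ve$, so the entropy bound forces it to be uniform. It then has the same variance as $\gamma_0$ and $\gamma_1$, which forces $\gamma_1=\gamma_0+r$. Comparing with the coupling that exchanges the two halves gives $2h(r)\le h(r-\ve)+h(r+\ve)$. So $h$ is convex.
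\end{remark}

\subsection{Sharpness at the endpoint}
The following completes the proof of Theorem \ref{T:2}, on choosing $M\in(N'-1,N)$.

\begin{proposition}[One dimension is lost]
Let $1<N<\infty$ and $0<M<N$. For small $\eta>0$, the interval $X=[1,1+\eta]$ with $\mm=x^M dx$ satisfies $\CD^e_\infty(0,N)$. It does not satisfy $\CD^e(0,N')$ for any $N'<M+1$.
\end{proposition}
\begin{proof}
Dilating a measure in $\DD$ supported near $1$ by the factor $1+\ve t$ gives the unique $W_2$-geodesic between its ends. Along it, $e^{-\Ent/N'}$ is proportional to $(1+\ve t)^{(M+1)/N'}$, which is strictly convex. This proves the second claim.

For the first, let $\mu_0\neq\mu_1$ be in $\DD$ and put $a=W_\infty(\mu_0,\mu_1)/2\le\eta$. By iteration and a dyadic limit, it suffices to find $Z_i\sim\mu_i$ and $Z$ with $|Z-Z_i|\le a$ and $\Ent(Z)\le F_N(E_0,E_1,0)$.

Let $(Z_0,Z_1)$ be the monotone coupling, which is $W_\infty$-optimal, and let $\bar Z=(Z_0+Z_1)/2$. Then $Z_0=\bar Z-v(\bar Z)$ and $Z_1=\bar Z+v(\bar Z)$ for a $1$-Lipschitz function $v$ on $X$ with $|v|\le a$. Choose $\xi\in(-1,1)$ so that $\lambda_0=\frac{1-\xi}2$ and $\lambda_1=\frac{1+\xi}2$ are proportional to $e^{-E_0/N}$ and $e^{-E_1/N}$. Put
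\[
\Lambda(y)=\lambda_0\log(1-y)+\lambda_1\log(1+y),\qquad I=\Lambda(\xi).
\]
Then $F_N(E_0,E_1,0)=\lambda_0E_0+\lambda_1E_1+NI$.

We take $Z=\bar Z+\phi(\bar Z)$, where $\phi$ is Lipschitz and satisfies $|\phi'|\le1/2$, $|\phi|\le\min\{|v|,a-|v|\}$, and
\begin{equation}\label{E:ex}
\log(1+\phi')+M\log(1+\phi/x)\ge\mathcal R:=\Lambda(v')+M\Lambda(v/x)-NI\qquad\text{a.e.}
\end{equation}
The bound on $|\phi|$ places $Z$ between $Z_0$ and $Z_1$ and gives $|Z-Z_i|\le a$. The law of $\bar Z$ is absolutely continuous, because its Lipschitz image $\mu_1$ is. By the change of variables for the monotone maps $x\pm v$ and $x+\phi$, \eqref{E:ex} says that the $\mm$-densities of $Z,Z_0,Z_1$ satisfy
\[
\log\rho(Z)\le\lambda_0\log\rho_0(Z_0)+\lambda_1\log\rho_1(Z_1)+NI .
\]
Taking expectations gives the required bound. It remains to construct $\phi$.

We have $\Lambda(y)\le\xi y$, and Pinsker's inequality gives $\Lambda(y)\le I-\frac12(\xi-y)^2$. In particular $I\ge\xi^2/2$, so $\mathcal R\le-\frac{N-1}2\xi^2+M|\xi|a$. If $|\xi|\ge2Ma/(N-1)$, we take $\phi=0$.

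Otherwise $|\xi|\le Ca\le C\eta$, where $C$ denotes constants depending only on $M$ and $N$. Since $I=\xi^2/2+O(\xi^4)$, for small $\eta$ we have
\begin{equation}\label{E:ex2}
\mathcal R\le(1+M-N)I-\tfrac12(\xi-v')^2\le\xi v'-\tfrac12v'^2-\tfrac{N-M}4\xi^2 .
\end{equation}
Let $B$ be large, assume $B\eta\le1$, and set
\[
\omega=\frac a\pi\sin\frac{\pi v}a,\qquad \phi=\xi\,\omega\cos\frac{\pi v}a+B(x-1)\omega^2 .
\]
For small $\eta$, $|\phi|\le|\xi\omega|+\omega^2\le|\omega|\le\min\{|v|,a-|v|\}$. Also
\[
\phi'=\xi v'\Big(1-\frac{2\pi^2\omega^2}{a^2}\Big)+B\omega^2+2B(x-1)\omega\omega',
\]
so $|\phi'-\xi v'-B\omega^2|\le C|\omega v'|$. Consequently $|\phi'|\le C\eta$ and $\phi'^2\le C(\eta^2v'^2+\omega^2)$. The left side of \eqref{E:ex} is therefore at least
\[
\phi'-\phi'^2-2M|\phi|\ge\xi v'+B\omega^2-C\big(|\omega v'|+|\omega\xi|+\omega^2+\eta^2v'^2\big).
\]
By Young's inequality this is at least the right side of \eqref{E:ex2}, if we choose first $B$ large and then $\eta$ small, both depending only on $M$ and $N$.
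\end{proof}

\subsection{The R\'enyi formulation}
\begin{proof}[Proof of Theorem \ref{T:3}]
Letting $N'\to\infty$ in the definition of $\CD_g(K,N)$ gives the second line of \eqref{E:CD} along the same geodesic, as in \cite{St}. By Theorem \ref{T:1}, $\CD^e_c(K,\infty)$ holds for every cost $c$.

\emph{Step 1: uniqueness.} We follow the argument of \cite{Gi,RS}. Suppose that the space is $h$-essentially non-branching. Call an $h$-optimal geodesic \emph{admissible} if all its marginals belong to $\DD$. We show that such a $\gamma$ is almost surely a function of $\gamma_t$, for each $t\in[0,1]$.

For $0<t<1$, recouple the past and the future independently given $\gamma_t$. The result is optimal by Lemma \ref{L:splice}. Essential non-branching, applied to it and to its time reversal, shows that both the future and the past are functions of $\gamma_t$.

Now suppose that $\gamma_{1/2}$ is not a function of $\gamma_0$. Bounded reweighting gives two admissible geodesics that start from the uniform measure on one compact set $Q$, with $\mm(Q)>0$, and have mutually singular laws at time $1/2$. Replace their first halves by geodesics given by $\CD^e_{h(2\cdot)}(K,\infty)$. Their average is admissible, so by the preceding paragraph their laws are mutually singular at each $t\in(0,1/2)$. By the entropy bound, each of these laws has positive density on a set of measure at least $(1-o(1))\mm(Q)$ as $t\to0$. But both lie in a neighbourhood of $Q$ of measure $(1+o(1))\mm(Q)$, a contradiction. The case $t=1$ is symmetric.

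By averaging, an admissible geodesic is determined in law by its end laws. Moreover, conditioning it on an event of positive probability gives an admissible geodesic and multiplies every $J(t)$ by the same constant.

\emph{Step 2: the entropic conditions.} Apply Step 1 with the cost $g$. The integrated form of \eqref{E:renyi} holds after conditioning on any event, so \eqref{E:renyi} holds almost surely. Take $t=1/2$ and use $\tau_{K,N}\ge\sigma_{K,N}$ and the concavity of $F_N$. This gives \eqref{E:CD} at $t=1/2$, which is the only case of the hypothesis used in proving Theorem \ref{T:1} and \eqref{E:main}. The first assertion follows.

\emph{Step 3: the sharp coefficients.} Let $\gamma$ be the admissible $h$-optimal geodesic between two measures in $\DD$. On $\{L=0\}$ the function $J$ is constant and \eqref{E:renyi} holds. By conditioning, we may thus assume that $L$ is bounded away from $0$.

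By Step 2, splicing and uniqueness, \eqref{E:CD} holds on every time subinterval for every conditioning of $\gamma$. Condition on the atoms of finite partitions that generate the Borel $\sigma$-algebra, and use martingale convergence. This gives the first line of \eqref{E:CD} almost surely, with $J^{1/N}$ in place of $e^{-\Ent/N}$ and the length of the segment in place of $\Theta$, for each fixed triple of times. Hence $J$ has a version that is positive and locally Lipschitz on $(0,1)$ and lower semicontinuous at $0$ and $1$.

The point $Z$ in Proposition \ref{P:change} has the law of $\gamma_t$, since its chain can be filled in to an admissible geodesic. The same conditioning argument therefore turns \eqref{E:change} into an almost sure inequality. Write $z(s)=z(\gamma_s,s)$, which is locally bounded by \eqref{E:z}. Optimizing over $\alpha_0+\alpha_1=2$ and using Fubini's theorem, we find that almost surely, for almost every $(t,r)$,
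\[
\frac12\sum_\pm\Big[\big(1\pm rz(t\pm r)\big)\frac{J(t\pm r)}{J(t)}\Big]^{\frac1{N-1}}\le\Big(\cos\sqrt{Kr^2L^2/N}\Big)^{\frac N{N-1}} .
\]
Let $a_\pm=O(r)$ be the logarithms of the two square brackets. Then, locally uniformly in $t$,
\[
a_++a_-+\frac{(a_+-a_-)^2}{4(N-1)}\le-KL^2r^2+O(r^4).
\]
Put $f=\log J$. As $r\to0$, $(a_++a_-)/r^2\to f''+2z'-z^2$ in distributions, and $(a_+-a_-)/(2r)\to f'+z$ in $L^2_{\rm loc}$. Likewise \eqref{E:third} gives $z'\ge z^2$ in distributions. Hence
\[
(f'+z)'+\frac{(f'+z)^2}{N'-1}\le-KL^2\qquad\text{for all }N'\ge N .
\]
This is the factorization of \cite{CMi}: $J=J_1J_2$, where $J_1=\exp(-\int z)$ is concave and $u=J_2^{1/(N'-1)}$ satisfies $u''+\frac{KL^2}{N'-1}u\le0$. H\"older's inequality applied to $J^{1/N'}=J_1^{1/N'}u^{1-1/N'}$ gives \eqref{E:renyi} on every interior time interval. Lower semicontinuity at $0$ and $1$ gives \eqref{E:renyi} itself, almost surely.

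Finally, let $\mu_0,\mu_1\ll\mm$ be any probability measures with finite transport cost. Restrict an optimal coupling to countably many disjoint product sets on which the positions and the densities $\rho_0,\rho_1$ are bounded. Replace each piece by the admissible geodesic between its marginals. The mixture is optimal. By Step 1, applied to two pieces at a time, the pieces have mutually singular laws at every time. So \eqref{E:renyi} holds almost surely for the mixture, which proves $\CD_h(K,N)$.
\end{proof}

\end{document}
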